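\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
    \newtheorem{thm}{Theorem}[section]
    \newtheorem{theorem}[thm]{Theorem}
    \newtheorem{claim}[thm]{Claim}
    \newtheorem{corollary}[thm]{Corollary}
    \newtheorem{lemma}[thm]{Lemma}
    \newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
    \newtheorem{definition}[thm]{Definition}
    \newtheorem{notation}[thm]{Notation}
    \newtheorem{remark}[thm]{Remark}
    \newtheorem{problem}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\sP}{\#\mathsf{P}}
\newcommand{\Bit}{\mathrm{BitSLP}}
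\newcommand{\Pos}{\mathrm{PosSLP}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\val}[1]{\langle #1\rangle}

\begin{document}

\title[One level of counting]
{Digits of periods and of straight-line programs need only one level of counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an integer given by a straight-line program.
We show that the sign and any prescribed bit of $X$ can be computed in randomized polynomial time with a $\sP$ oracle.
Hence $\Bit$ is equivalent to the permanent under randomized reductions.
In particular, it lies in $\PH^{\PP}$, which answers a question of Allender, Balaji and Datta.
The same bound holds for the digits of every real algebraic number, and of every period which is not a Liouville number.
For an arbitrary real period $\alpha$, a single $\sP$ query suffices to approximate $2^k\alpha$ modulo one, with $k$ written in binary.
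\end{abstract}

\maketitle

\section{Introduction}
All algorithms run on Turing machines, and integers are written in binary unless stated otherwise.
A \textit{straight-line program}, or \textit{circuit}, of size $s$ is a sequence of $s$ instructions, each of which produces the constant $1$, a variable, or the sum, difference or product of two earlier results.
A circuit without variables computes an integer $X$, which may have exponentially many bits.
The problem $\Pos$ asks whether $X>0$.
The problem $\Bit$ asks, given also $k$, for the $k$-th bit of $|X|$.

These problems were introduced by Allender, B\"urgisser, Kjeldgaard-Pedersen and Miltersen \cite{ABKM09} in order to measure the cost of exact real arithmetic.
They proved that $\cP^{\Pos}$ is the class of languages decided in polynomial time by constant-free Blum--Shub--Smale machines over the reals.
This class contains the sum-of-square-roots problem (cf.~\cite{Tiw92}).
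They also proved that $\Bit$ is $\sP$-hard, and that both problems lie in the counting hierarchy $\PP\cup\PP^{\PP}\cup\cdots$.
To our knowledge, the best upper bounds are
$$\Pos\in\PH^{\PP^{\PP}}\qquad\text{and}\qquad \Bit\in\PH^{\PP^{\PP^{\PP}}};$$
see \cite{ABKM09}, \cite{ABD14} and \cite{ABDP23}.
Since $\cP^{\PP}=\cP^{\sP}$, the lower bound for $\Bit$ has one level of counting, while the upper bound has three.

\begin{problem}[{\cite{ABD14}; cf.~\cite{ABDP23}}]\label{pro-main}
Determine the complexity of $\Bit$. Does it belong to $\PH^{\PP}$?
\end{problem}

A companion problem is to compute the $k$-th digit of a fixed real constant, with $k$ in binary.
For algebraic numbers, Datta and Pratap \cite{DP12} placed it in the counting hierarchy, and the bound of \cite{ABDP23} is the same as for $\Bit$.
Better algorithms are known for the constants which have a formula of Bailey--Borwein--Plouffe type \cite{BBP97}, but no such formula is known for $\sqrt2$.
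A natural class containing the algebraic numbers, $\pi$, $\log 2$ and $\zeta(3)$ is that of the \textit{real periods} of Kontsevich and Zagier \cite{KZ01}, i.e., the absolutely convergent integrals of rational functions over semi-algebraic sets, both defined over $\Q$.
We refer to \cite{Yos08} and \cite{TZ10} for earlier complexity bounds on periods.

In this note, we answer Problem \ref{pro-main} and treat all real periods at the same time.
We write $\|x\|$ for the distance from a real number $x$ to $\Z$.
Our main result is the following.

\begin{theorem}\label{thm-main}
Fix a real period $\alpha$, for instance $\alpha=1$. Then the following assertions hold.
\begin{enumerate}
\item Given a circuit computing an integer $X$, integers $k\in\Z$ and $q\ge1$, and $m$ in unary, one can compute a rational number $u$ with
$$\bigl\|2^kX\alpha/q-u\bigr\|\le 2^{-m}$$
in deterministic polynomial time with a single query to a $\sP$ function.
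\item $\Bit$ and $\Pos$ belong to $\cP^{\RP^{\sP}}$, and hence to $\BPP^{\sP}$ and to $\cP^{\NP^{\PP}}\subseteq\PH^{\PP}$.
\item If $\alpha$ is not a Liouville number (e.g., if $\alpha$ is algebraic), then the bound in \textup{(2)} also holds for computing the $k$-th digit of $\alpha$ in any fixed base.
\end{enumerate}
\end{theorem}

For $\Bit$, this matches the lower bound up to the use of random bits.

\begin{corollary}\label{cor-main}
We have $\BPP^{\Bit}=\BPP^{\sP}$ and $\PH^{\Bit}=\PH^{\PP}$.
Moreover, $\BPP^{\sP}$ contains every language decided in polynomial time by a constant-free Blum--Shub--Smale machine over the reals, and in particular the sum-of-square-roots problem.
\end{corollary}

\begin{remark}[Comparison with earlier approaches]\label{rmk-difference}
Let us explain where the levels of counting are saved, and which ingredients are borrowed.
\begin{enumerate}
\item The bounds of \cite{ABKM09} and \cite{ABD14} rest on Chinese remaindering, as in the uniform circuits for division \cite{HAB02}.
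For a product $M$ of exponentially many primes, one writes $X/M\equiv\sum_{p|M}Xh_p/p$ modulo one, where $h_p$ is the inverse of $M/p$ modulo $p$.
The sum costs one level of counting, the constants $h_p$ cost a second, and passing from $M$ to a power of two costs a third.
\item We instead approximate a negative power of two by the integral over $[0,1]$ of a polynomial with \textit{integer} coefficients (Claim \ref{claim-integral}).
The denominators then come from integrating monomials, so they have few bits.
Modulo these denominators, the numerators are sums of easily computed terms (Proposition \ref{pro-integral}).
All the exponentially long operations are now additions in $\mathbb{R}/\Z$, and they merge into a single sum.
\item The ingredients are classical when taken separately.
For the approximation of constants by integer polynomials, see \cite{Fer80}.
The arithmetic of the integral of $t^N(1-t)^N$ underlies the Gelfond--Shnirelman and Nair proofs of Chebyshev's estimate \cite{Nai82}.
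Coefficients of polynomials given by circuits were computed with counting oracles in \cite{KP07} and \cite{KS12}, and Lemma \ref{lem-trace} is a form of the usual Fourier inversion.
Proposition \ref{pro-floor} combines zero testing by a random modulus \cite{Sch79} with a binary search, as in the randomized protocol for comparing two integers \cite{Nis93}.
Newton iteration was used for the bits of algebraic numbers in \cite{DP12}.
\end{enumerate}
\end{remark}

We do not know whether the random bits can be removed from Theorem \ref{thm-main} (2), and we make no claim that the bound is optimal for $\Pos$.
We also mention the recent preprint \cite{OAI26}, which places the existential theory of the reals, a much more general problem than $\Pos$, at a fixed level of the counting hierarchy.

\section{Preliminaries}
In this section, we introduce a succinct way of describing rational numbers and show that it captures periods.
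We follow \cite{AB09} for complexity classes.
Recall that a $\sP$ function counts the strings of polynomial length which satisfy a polynomial-time predicate.

\begin{definition}\label{def-presentation}
A \textit{dyadic circuit} is a circuit in which the constant $1/2$ is also allowed.
A \textit{presentation} $\Pi=(G,w)$ consists of the following data.
\begin{enumerate}
\item A dyadic circuit, of size $s$ say, computing a polynomial $G=\sum_ac_ax^a$ in $r\ge 0$ variables.
\item A \textit{weight} $w:\{0,\dots,2^s-1\}^r\to\Q$, given by a Boolean circuit which outputs a numerator and a positive denominator of $w(a)$.
\end{enumerate}
The \textit{value} of $\Pi$ is $\val{\Pi}:=\sum_aw(a)c_a$.
We call $\Pi$ \textit{integral} if its circuit does not use the constant $1/2$.
The weight of an integral presentation is still allowed to have denominators.
\end{definition}

\begin{notation}\label{not-size}
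By induction, the $i$-th polynomial of a dyadic circuit has degree at most $2^{i-1}$, and the absolute values of its coefficients add up to at most $2^{2^i}$.
Let $\ell(\Pi)$ be the total bit length of $\Pi$.
It bounds $s$, $r$ and the number of output bits of $w$, so
$$|\val{\Pi}|\le 2^{2^{\ell(\Pi)+1}}.$$
Given two presentations $\Pi$ and $\Pi'$, we denote by $\Pi\otimes\Pi'$ the presentation obtained by making their variables disjoint and multiplying both the polynomials and the weights (extended by zero).
Then $\val{\Pi\otimes\Pi'}=\val{\Pi}\val{\Pi'}$, and $\Pi\otimes\Pi'$ is integral if both factors are.
Powers are always computed by repeated squaring.
\end{notation}

The next proposition is the only place where the counting oracle is called directly.

\begin{proposition}\label{pro-integral}
Given an integral presentation $\Pi$ and $m$ in unary, one can compute $u\in\Q$ with $\|\val{\Pi}-u\|\le2^{-m}$ in polynomial time with one query to a $\sP$ function.
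\end{proposition}

For its proof, we need a sum over roots of unity modulo a prime power which does not require constructing a finite field.
Let $p$ be a prime and $d,e\ge1$.
Let $I(p,d)$ be the set of monic irreducible polynomials $g\ne T$ in $\F_p[T]$ whose degree divides $d$.
We lift the coefficients of such a $g$ to $\{0,\dots,p-1\}$ and put
$$R_g:=(\Z/p^e)[T]/(g),\qquad \zeta_g:=T^{p^{de}}\in R_g.$$
The ring $R_g$ is a free $\Z/p^e$-module; let $\Tr:R_g\to\Z/p^e$ be its trace.

\begin{lemma}\label{lem-trace}
Let $G=\sum_ac_ax^a\in\Z[x]$ have degree less than $p^d-1$.
Then, for $0\le a<p^d-1$,
$$(p^d-1)\,c_a\equiv\sum_{g\in I(p,d)}\Tr\bigl(\zeta_g^{\,p^d-1-a}\,G(\zeta_g)\bigr)\pmod{p^e}.$$
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the ring of integers of the unramified extension of $\Q_p$ of degree $d$, and $\mu\subseteq\mathcal O$ the group of $(p^d-1)$-th roots of unity.
By Hensel's lemma, each lifted $g$ splits in $\mathcal O$.
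For $H\in\Z[T]$, the trace of $H(T)\in R_g$ is congruent modulo $p^e$ to the sum of $H(\tau)$ over the roots $\tau$ of $g$.
As $g$ runs through $I(p,d)$, these roots reduce to every element of $\F_{p^d}^*$ exactly once.
Write $\tau=\omega(1+p\eta)$ with $\omega\in\mu$ and $\eta\in\mathcal O$.
Then $\omega$ runs through $\mu$ exactly once, and $\tau^{p^{de}}\equiv\omega\pmod{p^e}$.
So the right hand side is congruent to $\sum_{\omega\in\mu}\omega^{-a}G(\omega)=(p^d-1)c_a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-integral}]
Let $s$ and $r$ be as in Definition \ref{def-presentation}.
After the substitution $x_i=x^{2^{s(i-1)}}$, we may assume that $G$ has a single variable, the exponents $a$ ranging over $0\le a<2^{rs}$.
Put $d:=rs+1$, so that $a<p^d-1$ for every such $a$ and every prime $p$.

Write $w(a)=u_a/v_a$.
For a prime $p$ dividing $v_a$, let $p^e$ be the exact power of $p$ in $v_a$, and let $h_{a,p}$ be an inverse of $(p^d-1)v_a/p^e$ modulo $p^e$.
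By the Chinese remainder theorem,
$$\frac1{v_a}\equiv\sum_{p|v_a}\frac{(p^d-1)h_{a,p}}{p^e}\pmod 1.$$
We multiply this by the \textit{integer} $u_ac_a$, apply Lemma \ref{lem-trace} and sum over $a$. This gives
\begin{equation}\label{eq-sum}\tag{\dag}
\val{\Pi}\equiv\sum_{a}\ \sum_{p|v_a}\ \sum_{g\in I(p,d)}t(a,p,g)\pmod 1,
\end{equation}
where $t(a,p,g)\in[0,1)$ is the fractional part of
$$p^{-e}\,u_a\,h_{a,p}\,\Tr\bigl(\zeta_g^{\,p^d-1-a}\,G(\zeta_g)\bigr).$$

Since $p^e\le v_a<2^{\ell(\Pi)}$ and $\deg g\le d$, we can encode each triple $(a,p,g)$ by a unique binary string $z$ of a common length $n$, polynomial in $\ell(\Pi)$.
The strings which encode a triple of (\ref{eq-sum}) are recognized in deterministic polynomial time, using the primality test of \cite{AKS04} and the irreducibility test of \cite{Rab80}.
The elements of $R_g$, and the exponents $p^{de}$ and $p^d-1-a$, have polynomially many bits.
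Hence $t(z):=t(a,p,g)$ is computed exactly in polynomial time, by repeated squaring and by running the circuit of $G$ in $R_g$.
Set $t(z):=0$ for all other strings of length $n$.

Let $F$ be the number of pairs $(z,i)$ with $i$ an integer and $1\le i\le 2^{n+m}t(z)$.
This is a $\sP$ function of the input.
The number $u:=F/2^{n+m}$ differs from $\sum_zt(z)$ by at most $2^n\cdot2^{-n-m}=2^{-m}$, and we conclude by (\ref{eq-sum}).
\end{proof}

The rest of this section is needed only for the statements on periods; it plays no role for $\Bit$ and $\Pos$.

\begin{lemma}\label{lem-newton}
Let $f$ be a real analytic function near a point $z_0\in\mathbb{R}^n$ which is algebraic over $\Q(z_1,\dots,z_n)$.
Then there are a neighborhood $U$ of $z_0$ and polynomials $G_j$, computed by dyadic circuits which can be written down in time polynomial in $j$, such that $|f-G_j|\le2^{-2^j}$ on $U$.
\end{lemma}
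\begin{proof}
First, we describe $f$ by a non-degenerate system of equations, following Artin and Mazur \cite{AM65}.
Let $B$ be the normalization of the domain $\Q[z,f]$.
It is finitely generated, and it is contained in the ring of real analytic germs at $z_0$, since that ring is integrally closed.
Write $B=\Q[z,y_1,\dots,y_h]/I$ with $y_1=f$.
The complex space $Y$ defined by $I$ is normal of pure dimension $n$, and $z\mapsto(z,y(z))$ is a holomorphic section of $Y\to\mathbb{C}^n$ near $z_0$.
As normal spaces are locally irreducible, the image of this section is a neighborhood of $(z_0,y(z_0))$ in $Y$.
So $Y\to\mathbb{C}^n$ is a local isomorphism there.
Hence there is $P=(P_1,\dots,P_h)$ with $P_i\in I\cap\Z[z,y]$ whose Jacobian matrix $P_y$ with respect to $y$ is invertible at $(z_0,y(z_0))$.

Second, we run Newton's method without division.
For a vector $y$ and an $h\times h$ matrix $J$, put
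$$\Phi_z(y,J):=\bigl(y',\ 2J-JP_y(z,y')J\bigr),\qquad y':=y-JP(z,y).$$
This is a polynomial map in $(z,y,J)$ with integer coefficients.
It fixes the point $v(z):=(y(z),P_y(z,y(z))^{-1})$.
Its differential in $(y,J)$ vanishes at that point: there we have $P=0$ and $JP_y=P_yJ=1$, so $dy'=dy-JP_y\,dy=0$, and the differential of the second component is $2\,dJ-dJ\,P_yJ-JP_y\,dJ=0$.
Thus there is $C\ge1$ such that
$$|\Phi_z(v)-v(z)|\le C|v-v(z)|^2$$
whenever $z$ is near $z_0$ and $|v-v(z)|\le1$, in the maximum norm.
Choose $v_0$ with coordinates in $\Z[1/2]$, and a small neighborhood $U$, such that $|v_0-v(z)|\le1/(2C)$ on $U$.
By induction, the $j$-th iterate satisfies $C|\Phi_z^{j}(v_0)-v(z)|\le2^{-2^j}$ on $U$.
We take for $G_j$ its first coordinate.
\end{proof}

We end this section with the approximation of periods by presentations.

\begin{lemma}\label{lem-period}
Let $\alpha$ be a real period.
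Then one can compute, in time polynomial in $j$, a presentation $\Pi_j$ with $|\alpha-\val{\Pi_j}|\le2^{-2^j}$.
\end{lemma}
\begin{proof}
The real numbers satisfying the conclusion are closed under multiplication: use $\otimes$, after increasing $j$ by a constant.
By Ayoub's description of the ring of periods (\cite{Ayo14}; cf.~\cite{Ayo15}), there are integers $r,n\ge0$ such that
$$(2\pi i)^r\alpha=\int_{[0,1]^n}h,$$
where $h$ is holomorphic on a neighborhood of the closed unit polydisc and algebraic over $\Q(z_1,\dots,z_n)$.
Let $f$ be the real part of the restriction of $(2i)^{-r}h$ to real points.
It is real analytic near $[0,1]^n$ and algebraic over $\Q(z_1,\dots,z_n)$, and $\alpha=\pi^{-r}\int_{[0,1]^n}f$.
So it suffices to treat $\int_{[0,1]^n}f$ and $1/\pi$.

By compactness, there is $\nu$, independent of $j$, such that each of the $2^{\nu n}$ standard subcubes $c+2^{-\nu}[0,1]^n$ of $[0,1]^n$ lies in a neighborhood given by Lemma \ref{lem-newton}.
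Let $G_{c,j}$ be the corresponding polynomials.
For $\int_{[0,1]^n}f$, we take the polynomial $2^{-\nu n}\sum_cG_{c,j}(c+2^{-\nu}z)$ with the weight $w(a)=\prod_i(a_i+1)^{-1}$, which integrates it over $[0,1]^n$.

For $1/\pi$, we use Ramanujan's series \cite{Ram14}
$$\frac1\pi=\sum_{a\ge0}\binom{2a}{a}^3\,\frac{42a+5}{2^{12a+4}}.$$
Its $a$-th term is at most $2^{-a-1}$, so the first $2^j$ terms give the required precision.
Put $Z:=2^{-12}x_0(1+x_1)^2(1+x_2)^2(1+x_3)^2$.
The sum of these terms is the value of the polynomial $\prod_{0\le i<j}(1+Z^{2^i})=\sum_{0\le a<2^j}Z^a$, with the weight equal to $(42a+5)/16$ at $(a,a,a,a)$ and to zero elsewhere.
\end{proof}

\section{Division by powers of two, Proof of Theorem \ref{thm-main}}
In this section, we extend Proposition \ref{pro-integral} to all presentations, pass from approximate fractional parts to exact digits, and prove Theorem \ref{thm-main}.

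The proof of Proposition \ref{pro-integral} needs denominators with polynomially many bits, whereas a dyadic circuit produces a denominator $2^E$ with $E$ exponentially large.
The proposition below trades this one large denominator for exponentially many small ones.

\begin{proposition}\label{pro-dyadic}
Proposition \ref{pro-integral} holds for all presentations, integral or not.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pro-dyadic}]
Let $\Pi=(G,w)$, and let $G_1,\dots,G_s=G$ be the polynomials of its circuit.
Put $\widetilde G_i:=2^{2^i}G_i$.
If $G_i=G_jG_k$, resp.\ $G_i=G_j\pm G_k$, with $j,k<i$, then
$$\widetilde G_i=2^{2^i-2^j-2^k}\widetilde G_j\widetilde G_k,\qquad\text{resp.}\qquad
\widetilde G_i=2^{2^i-2^j}\widetilde G_j\pm2^{2^i-2^k}\widetilde G_k,$$
and all these exponents are non-negative.
If $G_i$ is $1$, $1/2$ or a variable, then $\widetilde G_i$ is a non-negative power of two, possibly times a variable.
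So, with $E:=2^s$, we obtain in polynomial time an integral presentation $\widetilde\Pi=(2^EG,w)$ such that $\val{\Pi}=2^{-E}\val{\widetilde\Pi}$.

\begin{claim}\label{claim-integral}
Given $E\ge1$ and a power of two $N\ge16$, both in binary, one can compute in polynomial time an integral presentation $\Lambda$ with
$|\val{\Lambda}-2^{-E}|\le2^{-N/2}$.
\end{claim}

Assume Claim \ref{claim-integral} for the moment.
Let $N\ge16$ be the least power of two with $N/2\ge2^{\ell(\widetilde\Pi)+1}+m+1$; it has polynomially many bits.
By Notation \ref{not-size},
$$\bigl|\val{\Pi}-\val{\widetilde\Pi\otimes\Lambda}\bigr|\le|\val{\widetilde\Pi}|\cdot2^{-N/2}\le2^{-m-1}.$$
It remains to apply Proposition \ref{pro-integral} to the integral presentation $\widetilde\Pi\otimes\Lambda$, with $m+1$ in place of $m$.

\medskip\noindent
\textbf{Proof of Claim \ref{claim-integral} (End of Proof of Proposition \ref{pro-dyadic}):}
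Let $\varphi\in\Z[t]$ be the $(\log_2N)$-th iterate of $t\mapsto2t(1-t)$, and put $\theta:=1-2t$.
Since $1-2\cdot2t(1-t)=\theta^2$, we have $\varphi=(1-\theta^N)/2$.
On $[0,1]$, Bernoulli's inequality gives
$$0\le2^{-E}-\varphi^E\le2^{-E}E\,\theta^N\le\theta^N.$$
Consider the polynomial
$$\beta(t):=(2N+1)\binom{2N}{N}t^N(1-t)^N.$$
Its integral over $[0,1]$ is $1$.
As $\binom{2N}{N}\le4^N$ and $4t(1-t)=1-\theta^2$, we have $0\le\beta\le(2N+1)(1-\theta^2)^N$ on $[0,1]$.
Moreover, $|\theta|(1-\theta^2)\le2/(3\sqrt3)<1/2$ there. Therefore,
$$\Bigl|\int_0^1\beta\,\varphi^E\,dt-2^{-E}\Bigr|\le\int_0^1\beta\,\theta^N\,dt\le(2N+1)\,2^{-N}\le2^{-N/2}.$$
Finally, $\int_0^1\beta\,\varphi^E\,dt$ is the value of the presentation $\Lambda$ whose polynomial is
$$(2N+1)\,(1+x)^{2N}\,t^N(1-t)^N\,\varphi(t)^E\in\Z[t,x],$$
and whose weight on $t^ax^b$ is $1/(a+1)$ if $b=N$ and zero otherwise.
This polynomial has a circuit of size $O(\log N+\log E)$ which does not use $1/2$.
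The claim and the proposition follow.
\end{proof}

An approximation of $y$ modulo one does not tell on which side of a very close integer $y$ lies.
The next proposition settles this; it is the only step which uses random bits.

\begin{proposition}\label{pro-floor}
Let $(y_z)$ be a family of real numbers indexed by strings $z$. Suppose that the following conditions hold.
\begin{enumerate}
\item Given $z$, $j\ge0$, $q\ge1$, and $m$ in unary, one can compute $u\in\Q$ with $\|2^jy_z/q-u\|\le2^{-m}$ in deterministic polynomial time with a $\sP$ oracle.
\item Given $z$, one can compute in polynomial time an integer $L\ge1$, in binary, such that either $y_z\in\Z$ or $\|y_z\|\ge2^{-L}$.
\end{enumerate}
Then, given $z$ and $b\ge2$, one can compute $\lfloor y_z\rfloor$ modulo $b$ in polynomial time with an oracle in $\RP^{\sP}$.
\end{proposition}

\begin{proof}
Write $y=y_z$. We proceed in three steps.

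\medskip\noindent
\textbf{Step 1.} We define integers close to $2^jy$ and compute their residues.
Running the algorithm of (1) with $q=1$ and $m=4$, we get a well-defined rational number $r_j\in[-1/2,1/2)$ with $\|2^jy-r_j\|\le1/16$.
Let $n_j$ be the unique integer with $|2^jy-r_j-n_j|\le1/16$.
In particular, $|2^jy-n_j|\le9/16$.

Given $q$, compute $u$ with $\|2^jy/q-u\|\le1/(16q)$.
Then $qu-r_j$ is within $1/8$ of an integer congruent to $n_j$ modulo $q$.
Rounding it, we obtain $n_j$ modulo $q$.
Now put
$$\delta:=y-n_0,\qquad d_j:=n_j-2^jn_0.$$
Then $d_j$ modulo $q$ is also computable in polynomial time with a $\sP$ oracle, and
\begin{equation}\label{eq-delta}\tag{\ddag}
d_0=0,\qquad|\delta|\le9/16,\qquad|2^j\delta-d_j|\le9/16.
\end{equation}

\medskip\noindent
\textbf{Step 2.} We show that the set of pairs $(z,j)$ with $d_j\neq0$ belongs to $\RP^{\sP}$.
By (\ref{eq-delta}), we have $|d_j|\le2^j$.
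So if $d_j\ne0$, then it has at most $j$ prime factors.
Let $Q$ be the least power of two with $Q\ge\max(j^2,256)$.
There are at least $Q/\log_2Q$ primes up to $Q$ (cf.~\cite{Nai82}), and $j\le\sqrt Q\le Q/(2\log_2Q)$.
Hence a uniformly random $q\in\{1,\dots,Q\}$ fails to divide a non-zero $d_j$ with probability at least $1/(2\log_2Q)$.
We draw $2\log_2Q$ such moduli independently, and accept if $d_j$ is non-zero modulo one of them.
This test never accepts when $d_j=0$, and accepts with probability more than $1/2$ otherwise.

The bits of a $\sP$ function also form a language in $\RP^{\sP}$, and this class is closed under disjoint unions.
So a single oracle in $\RP^{\sP}$ provides both the residues of Step 1 and the zero test for $d_j$.

\medskip\noindent
\textbf{Step 3.} We determine the sign of $\delta$.
If $\delta=0$, then $d_L=0$ by (\ref{eq-delta}).
If $\delta\ne0$, then $y\notin\Z$ since $|\delta|<1$; thus $|2^L\delta|\ge1$ by (2), and $d_L\ne0$ by (\ref{eq-delta}).
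So one query decides whether $\delta=0$.

Suppose that $\delta\ne0$.
Starting from $[0,L]$, we repeatedly bisect an interval $[j,j']$ with $d_j=0$ and $d_{j'}\ne0$, keeping a half with the same property.
After $O(\log(2L))$ queries, we find $j$ with $d_j=0$ and $d_{j+1}\ne0$.
By (\ref{eq-delta}), we get $|2^{j+1}\delta|\le9/8$ and then $|d_{j+1}|\le27/16$.
Hence $d_{j+1}=\pm1$, and it has the same sign as $\delta$, again by (\ref{eq-delta}).
We read this sign from $d_{j+1}$ modulo $3$.

Finally, $\lfloor y\rfloor$ equals $n_0$ if $\delta\ge0$ and $n_0-1$ otherwise, and Step 1 gives $n_0$ modulo $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For (1), let $s$ be the size of the circuit computing $X$, so that $|X|\le2^{2^s}$.
The number $2^kX$ is computed by a dyadic circuit of polynomial size.
With the weight $1/q$, this gives a presentation $\Pi$ without variables whose value is $2^kX/q$.
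Let $j$ be the least integer with $2^j\ge|k|+2^s+m+1$.
It is polynomially bounded in the length of the input.
Let $\Pi_j$ be as in Lemma \ref{lem-period}; if $\alpha=1$, we simply take the constant $1$ with weight $1$. Then
$$\bigl|2^kX\alpha/q-\val{\Pi\otimes\Pi_j}\bigr|\le2^{|k|+2^s}\cdot2^{-2^j}\le2^{-m-1},$$
and (1) follows from Proposition \ref{pro-dyadic}, applied to $\Pi\otimes\Pi_j$ with $m+1$ in place of $m$.

For (2), consider the numbers $y=X/2^k$, indexed by a circuit and an integer $k\ge0$.
They satisfy the first condition of Proposition \ref{pro-floor} by (1) with $\alpha=1$, and the second with $L=k+1$.
So we can compute $\lfloor X/2^k\rfloor$ modulo $2$ in polynomial time with an oracle in $\RP^{\sP}$.
For $k=2^s+1$, the integer $\lfloor-X/2^k\rfloor$ equals $-1$ if $X>0$ and $0$ otherwise.
This decides $\Pos$ and yields a circuit for $|X|$.
The $k$-th bit of $|X|$ is then $\lfloor|X|/2^k\rfloor$ modulo $2$.
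The remaining inclusions hold because $\RP\subseteq\BPP\cap\NP$ and $\cP^{\BPP}=\BPP$ relative to every oracle, and because $\sP$ and $\PP$ oracles are polynomially equivalent.

For (3), we may assume that $\alpha\ge0$.
The $k$-th digit of $\alpha$ after the point in base $b$ is $\lfloor b^k\alpha\rfloor$ modulo $b$.
Since $b^k$ has a circuit of size $O(\log(2k))$, the numbers $y=b^k\alpha$ with $k\ge1$ satisfy the first condition of Proposition \ref{pro-floor} by (1).
As $\alpha$ is not a Liouville number, there is an integer $C\ge1$ such that, for all $k\ge1$, either $b^k\alpha\in\Z$ or $\|b^k\alpha\|\ge2^{-Ck}$.
So the second condition holds with $L=Ck$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
By \cite{ABKM09}, we have $\cP^{\sP}\subseteq\cP^{\Bit}$.
Together with Theorem \ref{thm-main} (2), this gives the two equalities, since $\BPP^{\BPP}=\BPP$ and $\PH^{\PH}=\PH$ relative to every oracle.
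By \cite{ABKM09} again, the languages in the last assertion lie in $\cP^{\Pos}$, which is contained in $\BPP^{\sP}$ by Theorem \ref{thm-main} (2).
\end{proof}

\end{document}
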